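\documentclass[11pt]{amsart}
\usepackage{fullpage,amssymb,amsmath,amsthm}
\usepackage[colorlinks=true]{hyperref}
\numberwithin{equation}{section}
\newtheorem{teo}{Theorem}[section]
\newtheorem{pro}[teo]{Proposition}
\newtheorem{lem}[teo]{Lemma}
\newtheorem{cor}[teo]{Corollary}
\theoremstyle{remark}
\newtheorem{rem}[teo]{Remark}
\newcommand{\CC}{\mathbb C}
\newcommand{\RR}{\mathbb R}
\newcommand{\ZZ}{\mathbb Z}
\newcommand{\PP}{\mathbb P}
\newcommand{\calB}{\mathcal B}
\newcommand{\calH}{\mathcal H}
\newcommand{\calM}{\mathcal M}
\newcommand{\tU}{\widetilde U}
\newcommand{\eps}{\varepsilon}
\newcommand{\ip}[2]{\langle #1,#2\rangle}
\DeclareMathOperator{\PU}{PU}
\DeclareMathOperator{\Aut}{Aut}
\DeclareMathOperator{\Out}{Out}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\hgt}{ht}
\DeclareMathOperator{\lk}{lk}

\title{Strong rigidity of complex hyperbolic hyperplane complements}
\author{Claude}
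\date{Autonomous unpublished manuscript}

\begin{document}
\begin{abstract}
A finite volume ball quotient of dimension at least two is determined by its fundamental group. If one removes a totally geodesic divisor whose branches cross orthogonally, as one does to obtain the moduli space of smooth cubic surfaces, the space remains aspherical, but its fundamental group is no longer a lattice. We prove that rigidity survives: every isomorphism between finite index subgroups of two such groups is induced by a unique holomorphic or antiholomorphic isomorphism of the corresponding covers. We deduce that each of these groups has finite index in its abstract commensurator. We also give a topological criterion for a homomorphism from the fundamental group of a quasi-projective manifold to come from a holomorphic map. The proofs use harmonic maps to an explicit complete K\"ahler metric whose curvature is very strongly negative in the sense of Siu.
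\end{abstract}
\maketitle

\section{Introduction}
Let $\calB$ be the complex ball of dimension $n\ge2$, and let $\Gamma\subseteq\PU(n,1)$ be a lattice. By the theorems of Mostow \cite{Mos} and Prasad \cite{Pra}, the group $\Gamma$ determines $\calB/\Gamma$ up to complex conjugation. Siu \cite{Siu} found an explanation of this by harmonic maps, which Jost--Yau \cite{JY} extended to quotients with cusps. The moduli spaces that are uniformized by the ball, however, are usually not of the form $\calB/\Gamma$. The singular objects are parameterized by a totally geodesic divisor, and removing this divisor changes the fundamental group drastically.

We consider the following class of spaces. An \emph{orthogonal arrangement} for $\Gamma$ is a locally finite set $\calH$ of complex hyperplanes in $\calB$, consisting of finitely many $\Gamma$-orbits, such that the stabilizer of each hyperplane acts on it with finite covolume, and any two distinct hyperplanes are disjoint or orthogonal. We write $\calB^\circ$ for the complement of the hyperplanes, and call the orbifold $U=\calB^\circ/\Gamma$ an \emph{orthogonal arrangement complement}. Its fundamental group $\Pi$ acts on the universal cover $p:\tU\to\calB^\circ$, and there is an exact sequence
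\begin{equation}\label{E:ext}
1\longrightarrow N\longrightarrow\Pi\stackrel{\rho}{\longrightarrow}\Gamma\longrightarrow1,\qquad N=\pi_1(\calB^\circ).
\end{equation}
Examples exist in every dimension: take the hyperplanes orthogonal to the vectors of norm one in the standard Eisenstein lattice of signature $(n,1)$. For $n=4$ this gives the moduli space of smooth cubic surfaces \cite{ACTa}. Allcock--Carlson--Toledo \cite{ACTb} proved that $\tU$ is contractible, and that the group $\Pi$ for cubic surfaces is not a lattice in a Lie group with finitely many components. It is thus natural to ask whether the Mostow--Prasad theorem holds for $U$.

The closest earlier result is due to Belegradek \cite{Bel}, who treated the case where the divisor is smooth and compact. He showed that $\Out(\Pi)$ is finite, and that a homotopy equivalence of two such complements gives rise to an isometry of the ambient ball quotients; see also \cite{BH}. The isometry comes from the induced isomorphism of the lattices, and so describes the original isomorphism modulo $N$. For cubic surfaces, Baldi--Farb--Javanpeykar--Stover \cite{BFJS} recently proved that $N$ is characteristic in $\Pi$, and raised the question of the automorphisms and commensurations of $\Pi$. The spaces $\calM_{0,5}$ and $\calM_{0,6}$ are also orthogonal arrangement complements, and for them rigidity follows from Korkmaz's theorem on the curve complex \cite{Kor}. Our main result settles the general case. We say that a map is \emph{$\pm$holomorphic} if it is holomorphic or antiholomorphic.

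\begin{teo}\label{T:rigid}
Let $U_1,U_2$ be orthogonal arrangement complements of dimension at least $2$, and let $\alpha:\Lambda_1\to\Lambda_2$ be an isomorphism between finite index subgroups of their fundamental groups. There is a unique $\pm$holomorphic isomorphism $F:\tU_1\to\tU_2$ with $F\circ\lambda=\alpha(\lambda)\circ F$ for all $\lambda\in\Lambda_1$.
\end{teo}

The lattices need not be arithmetic or cocompact, the hyperplanes may cross and may run into the cusps, and $\alpha$ is not assumed to respect any structure at infinity. In this generality $\alpha$ need not preserve $N$, and $F$ need not be an isometry for the ball metrics. The theorem therefore cannot be reduced to the rigidity of $\Gamma$.

Let $\Aut^\pm(\tU)$ be the group of $\pm$holomorphic automorphisms of $\tU$. For the ball this group has positive dimension, and an arithmetic lattice has infinite index in its commensurator. Removing any nonempty orthogonal arrangement destroys both properties, and gives the analogue of the theorems of Royden and Ivanov for moduli of curves.

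\begin{teo}\label{T:comm}
If $\calH\ne\emptyset$, then $\Pi$ has finite index in $\Aut^\pm(\tU)$, and $\Aut^\pm(\tU)$ is the abstract commensurator of $\Pi$. The group $\Out(\Pi)$ is finite, and is the group of $\pm$holomorphic automorphisms of the orbifold $U$.
\end{teo}

We obtain Theorem~\ref{T:rigid} from a statement about maps from arbitrary varieties. Up to a finite cover, $U$ is the complement of a normal crossing divisor in the toroidal compactification of $\calB/\Gamma$. We call the elements of the local fundamental groups along this divisor \emph{multitwists}, and we call a subgroup of $\Pi$ \emph{dense} if its image in $\PU(n,1)$ is Zariski dense. For compact varieties and ball quotients, the following dichotomy goes back to Siu, Sampson and Carlson--Toledo \cite{Siu,Sam86,CT}; see \cite{DaMe} for a related result on moduli of curves.

\begin{teo}\label{T:maps}
Let $V$ be a manifold that finitely covers $U$, and let $Z$ be the complement of a simple normal crossing divisor $E$ in a connected projective manifold. Let $\alpha:\pi_1(Z)\to\pi_1(V)$ be a homomorphism with dense image, which sends some positive power of the loop around each component of $E$ to a multitwist. Then at least one of the following holds:
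\begin{enumerate}
\item $\alpha$ is induced by a unique $\pm$holomorphic map $Z\to V$;
\item there is a dominant rational map from $Z$ to a curve such that $\alpha$ is trivial on the fundamental group of a general fiber.
\end{enumerate}
\end{teo}

For instance, let $\calM_m$ be the moduli space of marked smooth cubic surfaces \cite{ACTa}. It is an affine manifold, is defined over $\RR$, and carries a universal family. Theorem~\ref{T:maps} therefore gives:

\begin{cor}
Let $\alpha:\pi_1(Z)\to\pi_1(\calM_m)$ be as in Theorem~\ref{T:maps}, and suppose that (2) fails. Then $\alpha$ or its complex conjugate is the monodromy of a unique holomorphic family of marked smooth cubic surfaces over $Z$. If $Z$ is projective, then (2) holds for every $\alpha$ with dense image. \qed
\end{cor}

The obstacle to applying Siu's method is that the ball metric on $U$ is incomplete. We replace it by a complete K\"ahler metric with very strongly negative curvature. Modifications of the ball metric along a divisor were introduced by Mostow--Siu \cite{MS} for compact branched covers, and developed in \cite{Zhe,Der,GH}; the complete metrics of \cite{Bel} are Riemannian. An extra difficulty for us is that parallel hyperplanes become arbitrarily close in a cusp, so that the modifications along them would overlap. We deal with this by modifying the cusp too, in such a way that its cross-section does not collapse. A single Legendre transform performs both modifications.

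In Section~\ref{S:example} we use $\calM_{0,5}$ to show what form a rigidity theorem can take. Section~\ref{S:groups} describes $U$ at infinity and shows that isomorphisms send meridians to roots of multitwists. The metric is constructed in Section~\ref{S:metric}, and the harmonic maps in Section~\ref{S:harmonic}. We prove Theorems~\ref{T:rigid} and~\ref{T:maps} in Section~\ref{S:rigid}, and Theorem~\ref{T:comm} in Section~\ref{S:comm}. The curvature computation is in Appendix~\ref{S:app}.

\begin{rem}
Orthogonality is used both for the group theory and for the metric. Our results do not cover the ball quotient models for plane quartics or cubic threefolds, where hyperplanes also meet at other angles.
\end{rem}

\section{A motivating example}\label{S:example}
Deligne--Mostow \cite{DM} realize $\calM_{0,5}$ as an arrangement complement in several ways. Consider the weights
$$
\tfrac15(2,2,2,2,2)\qquad\text{and}\qquad\tfrac13(1,1,1,1,2).
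$$
In both cases the hyperplanes correspond to collisions of two points of total weight less than $1$, and no three points can collide in the interior of the ball. Two hyperplanes that meet are then mirrors of commuting reflections, so the arrangements are orthogonal.

The first lattice is cocompact, while the second has cusps. The loop around the divisor where the last two points collide maps to a reflection of order $5$ in the first lattice, and to a parabolic element in the second. Thus one group has two different presentations \eqref{E:ext}. The identity of this group is induced by a biholomorphism, but not by an isometry of the two ball metrics, and it takes a loop around a hyperplane to a loop around a cusp. A proof of Theorem~\ref{T:rigid} must therefore treat hyperplanes and cusps on the same footing. In the metric of Section~\ref{S:metric} both lie at infinite distance.

\section{The fundamental group of an arrangement complement}\label{S:groups}
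\subsection{Preliminaries on cusps}
We regard $\calB$ as the set of negative lines for a hermitian form $\ip{\ }{\ }$ of signature $(n,1)$ on $\CC^{n+1}$. Each $H\in\calH$ is orthogonal to a vector $r_H$ of norm $1$. For each cusp of $\Gamma$ we choose an isotropic vector $e$, equivariantly up to scalars of modulus one, and set $\hgt_e[v]=-\ip vv/|\ip ve|^2$. A dense subgroup of $\Pi$ has no finite orbit on $\PP^n$, and finite index subgroups are dense by Borel's density theorem.

Given $e$, choose orthonormal vectors $r_1,\dots,r_{n-1}$ in $e^\perp$, and an isotropic vector $f$ orthogonal to them with $\ip fe=1$. We get coordinates
\begin{equation}\label{E:cusp}
v=f+\sum_{j<n}\zeta_jr_j+\zeta_ne,\qquad -\hgt_e[v]=\ip vv=\sum_{j<n}|\zeta_j|^2+2\operatorname{Re}\zeta_n.
\end{equation}
Throughout the paper we put $\tau_1=\exp(3n)$.

\begin{lem}\label{L:cusp}
After rescaling the vectors $e$, the horoballs $O_e=\{\hgt_e>1/(4\tau_1)\}$ form a locally finite family with disjoint closures, and $O_e$ meets only those hyperplanes of $\calH$ that pass through $e$. In suitable coordinates \eqref{E:cusp}, these are the hyperplanes $\{\zeta_j=a\}$ with $j<n$ and $a\in S_j$, where each $S_j\subseteq\CC$ is either empty, or infinite and uniformly discrete.
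\end{lem}
\begin{proof}
Lengthening the vectors $e$ shrinks the horoballs, and sufficiently small ones are disjoint and locally finite. The cusps of the stabilizer $\Gamma_H$ of $H\in\calH$ are cusps of $\Gamma$. Outside the horoballs centered at them $H$ is $\Gamma_H$-cocompact, and so misses all sufficiently small horoballs. This gives the first assertion.

The hyperplanes through $e$ are preimages of affine hyperplanes of $\CC^{n-1}$. Two of these that are not parallel meet, and hence are orthogonal. Each $S_j$ is discrete and invariant under a cocompact group of translations.
\end{proof}

For the rest of this section we assume that $\Gamma$ is \emph{neat}, by which we mean torsion-free with unipotent cusp stabilizers. This can be arranged by passing to a normal subgroup of finite index. The toroidal compactification $\overline Y$ of $\calB/\Gamma$ is then a projective manifold \cite{AMRT,Mok}. Near its boundary it has coordinates $\zeta_1,\dots,\zeta_{n-1}$ and $\exp(c\zeta_n)$ for some $c>0$, so Lemma~\ref{L:cusp} shows that $\overline Y-U$ has normal crossings. (For cubic surfaces this transversality is proved in \cite{CMGHL}, where it distinguishes the toroidal compactification from the Kirwan blowup.)

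A \emph{meridian} is an element of $\Pi$ given by a small loop around a branch of $\overline Y-U$. A \emph{multitwist} is an element given by a loop in a small neighborhood of a point of $\overline Y$; it is a product of powers of commuting meridians. We call it \emph{interior} if the point lies in $\calB/\Gamma$. The property of having a positive power that is a multitwist does not depend on the choice of a neat subgroup.

Linking numbers define a $\Pi$-equivariant homomorphism $\lk:N\to\bigoplus_{H\in\calH}\ZZ$, which is nonzero on every nontrivial interior multitwist. We also need the \emph{cusp groups} $P=\pi_1((O_e\cap\calB^\circ)/\Gamma_e)$. Such a group is an extension of the Heisenberg lattice $\Gamma_e$ by $N_e=\prod_j\pi_1(\CC-S_j)$. The meridian of the cusp is central in $P$, and maps to a generator of the center of $\Gamma_e$. The group $P$ injects into $\Pi$, because $O_e\cap\calB^\circ$ is homotopy equivalent, by inclusion, to the complement in $\calB$ of the hyperplanes through $e$.

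\subsection{Centralizers}
In a complete $\mathrm{CAT}(0)$ space, the barycenter of a finitely supported probability measure is $1$-Lipschitz for the Wasserstein distance $W_1$ \cite[Thm.~6.3]{Stu}. In particular, if $t$ is an isometry and $z'$ is the barycenter of $z,tz,\dots,t^{k-1}z$, then
\begin{equation}\label{E:root}
d(z',tz')\le d(z,t^kz)/k.
\end{equation}
The displacement $d_t(z)=d(z,tz)$ is convex. If $t'$ commutes with $t$, then the nearest point projection to a closed sublevel set of $d_t$ commutes with $t'$, and so does not increase $d_{t'}$.

Let $X$ be the completion of $\tU$ for the pullback of the ball metric, normalized to have curvature at most $-1$. By \cite[Thm.~3.1]{ACTb}, $X$ is a $\mathrm{CAT}(-1)$ space. It maps to $\calB$. Over a small ball centered at a point of $\calB$, each component of the preimage has a single point over the center, and is stabilized exactly by the corresponding abelian group of interior multitwists. We call the components of the preimages of the $O_e$ \emph{lifted horoballs}. Their stabilizers are the cusp groups.

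\begin{lem}\label{L:cent}
To each $t\in\Pi$ that is not an interior multitwist one can attach, equivariantly under conjugation, a subset $L(t)\subseteq X$ that is either a geodesic line translated by $t$, or a lifted horoball. Commuting elements have the same subset. Consequently, either the centralizer of $t$ has a homomorphism to $\RR$ that has abelian kernel and is nonzero on $t$, or it lies in a cusp group. In both cases its image in $\Gamma$ is solvable.
\end{lem}
\begin{proof}
If $\inf d_t>0$, then the orbits of $t$ are quasi-geodesics by \eqref{E:root}. As $X$ is complete and $\mathrm{CAT}(-1)$, $t$ has a unique axis, which we take as $L(t)$. The centralizer acts on the axis by translations, and the kernel of this action fixes a point, so is abelian. An element that commutes with $t$ and has no fixed point has the same axis.

The complement $K$ of the horoballs $O_e$ is $\Gamma$-cocompact. Covering it by finitely many orbits of small balls as above, we find $\eps_0>0$ such that an element moving some point over $K$ by at most $\eps_0$ is an interior multitwist. Thus if $\inf d_t=0$, the nonempty convex set $\{d_t\le\eps_0\}$ lies in a single lifted horoball, which we take as $L(t)$. For two commuting elements of this kind the two convex sets meet, by projecting one to the other.
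\end{proof}

\begin{cor}\label{C:cent}
A dense subgroup of $\Pi$ has trivial centralizer. The group $\Pi$ has no nontrivial finitely generated abelian normal subgroup.
\end{cor}
\begin{proof}
An element $t$ centralizing a dense subgroup is an interior multitwist, by Lemma~\ref{L:cent}. The support of $\lk(t)$ is a finite invariant set of hyperplanes, hence empty, and $t=1$.

Let $A$ be a finitely generated abelian normal subgroup. If some $t\in A$ were not an interior multitwist, then $L(t)$ would be $\Pi$-invariant, and $\Gamma$ would be solvable. So $A$ consists of interior multitwists, and the support of $\lk(A)$ is again finite and invariant.
\end{proof}

\begin{pro}\label{P:merid}
In the setting of Theorem~\ref{T:rigid}, with neat lattices, let $m\in\Pi_1$ be a meridian and let $t=m^a\in\Lambda_1$ with $a>0$. Then a positive power of $\alpha(t)$ is a multitwist.
\end{pro}
\begin{proof}
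Let $C$ be the centralizer of $t$ in $\Lambda_1$. We claim:
\begin{enumerate}
\item[(i)] no homomorphism $C\to\RR$ with abelian kernel is nonzero on $t$;
\item[(ii)] every $z\in\Pi_1$ that centralizes $C$ has a positive power in $\langle m\rangle$.
\end{enumerate}

Suppose first that $m$ encircles a hyperplane $H$. It is central in the fundamental group of the normal circle bundle of $(H-\bigcup_{H'\ne H}H')/\Gamma_H$, so $\rho(C)$ contains a finite index subgroup of $\Gamma_H$. This subgroup is a lattice in the automorphism group of $H$, and $\dim H\ge1$. Hence $\rho(C)$ is not solvable, which gives (i), and $H$ is the only hyperplane that can have a finite orbit under it. By Lemma~\ref{L:cent}, $z$ is an interior multitwist, and therefore $\lk(z)=b[H]$ for some $b$. The same reasoning applies to $z^at^{-b}$, which has linking numbers zero and so is trivial.

Suppose now that $m$ is the meridian of a cusp with group $P$, so that $C\supseteq P\cap\Lambda_1$. If $N_e\ne1$, then $C$ contains a nonabelian free group. If $N_e=1$, then $P\cap\Lambda_1$ is a Heisenberg lattice, and a power of $t$ lies in its commutator subgroup. This gives (i). The displacement of $t$ tends to zero deep in the lifted horoball stabilized by $P$, so this horoball is $L(t)$, and $z\in P$. The element $\rho(z)$ is central in $\Gamma_e$, so $zm^{-b}\in N_e$ for some $b$. In a product of nonabelian free groups, finite index subgroups have trivial centralizer. Thus $z=m^b$.

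We now apply Lemma~\ref{L:cent} to $\alpha(t)$. If it is not an interior multitwist, then by (i) the group $\alpha(C)$ lies in a cusp group. Let $c\in\Lambda_2$ be a positive power of the meridian of that cusp. Then $\alpha^{-1}(c)$ centralizes $C$ and has infinite order, so by (ii) the elements $\alpha(t)$ and $c$ have a common nontrivial power.
\end{proof}

\section{A complete K\"ahler metric}\label{S:metric}
In this section $\Gamma$ is any lattice. Following Siu \cite{Siu}, a K\"ahler metric has \emph{very strongly negative curvature} if its curvature operator is negative definite on $\Lambda^{1,1}$. The operator always vanishes on $\Lambda^{2,0}\oplus\Lambda^{0,2}$. So the sectional curvature of such a metric is negative, and the hermitian sectional curvature of complex tangent vectors $X_1,X_2$ is nonpositive, and zero only if $(X_1\wedge X_2)^{1,1}=0$.

\subsection{The potential}
We need one function for the hyperplanes and one for the cusps. Let $\eps>0$ be small. Choose a smooth probability density $\mu$ on $[-\eps,\infty)$ that has mean zero, vanishes on $[2\eps,\infty)$, and is a positive constant near $-\eps$. For $x>-\eps$ put $\varphi(x)=\int_{-\eps}^x(x-u)\mu(u)\,du$. Then $\varphi(x)=x$ for $x\ge2\eps$, near $-\eps$ the function $\varphi$ is a multiple of $(x+\eps)^2$, and
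\begin{equation}\label{E:phi}
\varphi''\ge0,\qquad0<\varphi'\le1,\qquad0\le\varphi-x\le\eps,\qquad\varphi/\varphi'\le x+\eps.
\end{equation}
Define $x(t)$ and $k(t)$ for $t>0$ by
$$
t\,x'(t)=\varphi(x(t)),\qquad t\,k'(t)=x(t),\qquad x(t)=k(t)=t\ \text{ for }t\ge2\eps,
$$
and put $\chi(t)=k(t)-t$. We have $|x(t)-t|\le3\eps$, and $x(t)+\eps\asymp1/|\log t|$ as $t\to0$.

Next choose a smooth function $q$ on $(0,\infty)$ with $0\le q'\le\frac1{2n}$, such that $q(\sigma)=\frac\sigma{2n}$ near $0$ and $q(\sigma)=1$ for $\sigma\ge3n$. For $\tau>1$ define $\Delta$ and $\psi$ by
$$
\log\Delta(\tau)=\int_{\log\tau}^\infty\Big(\frac1{q(\sigma)}-1\Big)d\sigma,\qquad\tau^2\psi''(\tau)=1-\Delta(\tau),\qquad\psi(\tau)=0\ \text{ for }\tau\ge\tau_1.
$$
Then $\Delta\ge1$ and $\psi'\ge0$. As $\tau\to1$ we have $\Delta\asymp(\tau-1)^{-2n}$ and $\psi'\asymp(\tau-1)^{1-2n}$. Differentiating, with $q=q(\log\tau)$, we get
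\begin{equation}\label{E:Delta}
\Delta-\tau\Delta'=\frac\Delta q,\qquad\tau^2\Delta''=(1-q+q')\frac\Delta{q^2}\le\Big(1+\frac1{2n}\Big)\frac\Delta{q^2}.
\end{equation}

Let $\Omega$ be the set of $v$ with $\ip vv\le-\frac12$ and $|\ip ve|^2>1$ for all cusps $e$. We say that $H\in\calH$ is \emph{active} at $v\in\Omega$ if $|\ip v{r_H}|^2\le2\eps$, and that a cusp $e$ is \emph{active} at $v$ if $|\ip ve|^2\le\tau_1$.

\begin{lem}\label{L:active}
For $\eps$ small enough, the following holds at every $v\in\Omega$. The active hyperplanes are pairwise orthogonal, so there are at most $n$ of them. At most one cusp is active, and all active hyperplanes pass through it.
\end{lem}
\begin{proof}
An active hyperplane is at distance $O(\sqrt\eps)$ from $[v]$, and an active cusp has $\hgt_e[v]\ge1/(2\tau_1)$. If all heights of $[v]$ are less than $1/(2\tau_1)$, then $[v]$ lies in a fixed cocompact set. By local finiteness the active hyperplanes then have a common point, and so are orthogonal.

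Otherwise $\hgt_e[v]\ge1/(2\tau_1)$ for a unique $e$. The active hyperplanes meet $O_e$, so they have the form $\{\zeta_j=a\}$, and $|\zeta_j-a|^2=|\ip v{r_H}|^2/|\ip ve|^2\le2\eps$ at $[v]$. As $S_j$ is uniformly discrete, this holds for at most one $a$ for each $j$.
\end{proof}

We fix such an $\eps$, so small that also
\begin{equation}\label{E:eps}
6n\eps<1,\qquad1+\tfrac1{2n}<(1+\tfrac1n)(1-4n\eps)^2.
\end{equation}
For $[v]\in\calB^\circ$, the numbers $s>0$ with $\sqrt s\,v\in\Omega$ form a half-line. On it we consider
$$
\Psi_v(s)=\log s+s\ip vv+\sum_H\chi(t_H)+\sum_e\psi(\tau_e),\qquad t_H=s|\ip v{r_H}|^2,\quad\tau_e=s|\ip ve|^2.
$$
Only active terms contribute to the sums. With $x_H=x(t_H)$ we find
\begin{align}
s\Psi_v'&=1+s\ip vv+\sum_H(x_H-t_H)+\sum_e\tau_e\psi'(\tau_e),\label{E:crit}\\
-s^2\Psi_v''&=D:=\Delta-\sum_H\big(\varphi(x_H)-x_H\big).\label{E:D}
\end{align}
Here $\Delta$ means $\Delta(\tau_e)$ if $e$ is active, and $1$ if no cusp is active. Thus $\Delta/2\le D\le\Delta$, and $\Psi_v$ is strictly concave. The right side of \eqref{E:crit} is positive near the left end of the half-line, and negative for large $s$. Hence $\Psi_v$ has a unique, nondegenerate, maximum.

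The function $\kappa(v)=\max_s\Psi_v(s)$ is smooth, and $\kappa(cv)=\kappa(v)-\log|c|^2$. Therefore
$$
\omega=i\partial\bar\partial\kappa
$$
is a $\Gamma$-invariant closed $(1,1)$-form on $\calB^\circ$. From now on $x_H$, $\tau_e$ and the word ``active'' refer to the maximizing value of $s$, so they depend only on the point of $\calB^\circ$. Where nothing is active, $\omega$ is the ball metric.

Let $\xi_H$ and $\xi_e$ be the holomorphic vector fields induced by the linear maps $v\mapsto\ip v{r_H}r_H$ and $v\mapsto\ip vee$. The next result is an explicit computation, which we carry out in Appendix~\ref{S:app}.

\begin{pro}\label{P:curv}
The form $\omega$ is a K\"ahler metric with very strongly negative curvature. Where $H$, respectively $e$, is active, we have
\begin{equation}\label{E:norms}
|\xi_H|^2=|\partial x_H|^2\le2\varphi(x_H),\qquad|\xi_e|^2=|\partial\tau_e|^2\le2\tau_e^2/\Delta(\tau_e).
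\end{equation}
\end{pro}

\subsection{The geometry at infinity}
\begin{lem}\label{L:complete}
The metric $\omega$ is complete. For every $L>0$ there is a $\Gamma$-cocompact subset of $\calB^\circ$ such that, for every $z$ outside it, some hyperplane or cusp is active on the whole ball of radius $L$ about $z$.
\end{lem}
\begin{proof}
Let $K_\delta$ be the set where $x_H\ge-\eps+\delta$ for all $H$ and $\tau_e\ge1+\delta$ for all $e$. On $K_\delta$, the vanishing of \eqref{E:crit} bounds $-s\ip vv$ from above. So the heights are bounded above and the ball distances to the hyperplanes are bounded below, which shows that $K_\delta$ is cocompact in $\calB^\circ$.

The integrals $\int dx/\sqrt\varphi$ and $\int\sqrt\Delta\,d\tau/\tau$ diverge at $-\eps$ and at $1$. By \eqref{E:norms}, every bounded set therefore lies in some $K_\delta$, which gives completeness. For the same reason, if $x_H(z)$ is close enough to $-\eps$, or $\tau_e(z)$ to $1$, then $H$ or $e$ stays active within distance $L$ of $z$.
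\end{proof}

We give $\tU$ the pullback of $\omega$. It is now a Hadamard manifold on which $\Pi$ acts properly by isometries. Fix $o\in\tU$ and put $\gamma=1/(4n)$. We call $t\in\Pi$ \emph{tame} if there is a constant $C$ such that for every $R\ge1$ some $z\in\tU$ satisfies
$$
d(o,z)\le CR^{1/2-\gamma},\qquad d_t(z)\le CR^{-1/2-\gamma}.
$$

\begin{lem}\label{L:tame}
\begin{enumerate}
\item Multitwists are tame, and an element with a tame positive power is tame.
\item If $t_1,\dots,t_k$ are tame and commute, there is a constant $C$ such that for all $R_1,\dots,R_k\ge1$ some $z$ satisfies $d(o,z)\le C\sum R_j^{1/2-\gamma}$ and $d_{t_j}(z)\le CR_j^{-1/2-\gamma}$ for all $j$. In particular $t_1\cdots t_k$ is tame.
\end{enumerate}
\end{lem}
\begin{proof}
Consider a boundary point of $\overline Y$ lying on the hyperplanes $H_1,\dots,H_l$, and possibly on the divisor of a cusp $e$. Approach it along an orbit of the commuting fields $\xi_{H_j}$ and $\xi_e$, parameterized so that the linear equation of each $H_j$ has modulus $\exp(-R)$ and, in the cusp case, $\hgt_e=R$. For each $R$, a given multitwist at this point is represented by a closed orbit of a fixed linear combination of the same fields, along which these moduli and the height are constant.

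For large $R$ we have $t_{H_j}=O(\exp(-2R))$, so $\varphi(x_{H_j})=O(R^{-2})$. In the cusp case, the vanishing of \eqref{E:crit} shows that $e$ is active and that $\psi'(\tau_e)\asymp R$. Hence $\Delta(\tau_e)\asymp R^{2n/(2n-1)}$. By \eqref{E:norms}, all the fields have length $O(R^{-1/2-\gamma})$. This bounds the length of the loop and, after integration in $R$, the length of the path. So multitwists are tame. The assertion about powers follows from \eqref{E:root}.

For (2), project $o$ successively to the convex sets $\{d_{t_j}\le CR_j^{-1/2-\gamma}\}$. The $j$-th projection increases no displacement $d_{t_i}$, and increases the distance to $o$ by at most $CR_j^{1/2-\gamma}$.
\end{proof}

\section{Harmonic maps}\label{S:harmonic}
Let $V=\tU/\Lambda$ and $Z=\overline Z-E$ be as in Theorem~\ref{T:maps}. We give $Z$ a K\"ahler metric of Poincar\'e type. In a polydisc where $E=\{z_1\cdots z_k=0\}$, writing $z_j=\exp(-y_j+2\pi i\theta_j)$, such a metric is comparable to
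$$
\sum_{j\le k}\frac{dy_j^2+d\theta_j^2}{y_j^2}+\sum_{j>k}|dz_j|^2.
$$
It is complete and has finite volume. In this section $\alpha:\pi_1(Z)\to\Lambda$ is a homomorphism with dense image that sends the loops around the components of $E$ to tame elements.

\subsection{Existence}
\begin{lem}\label{L:energy}
There is a locally Lipschitz $\alpha$-equivariant map $f:\widetilde Z\to\tU$ whose energy over $Z$ is finite.
\end{lem}
\begin{proof}
The real oriented blowup of $\overline Z$ along $E$ is a compact manifold with corners with interior $Z$. Fix a continuous equivariant map $f_0$ from its universal cover to $\tU$. Cover $\overline Z$ by finitely many polydiscs as above, on which $y_j>1$, each relatively compact in a larger one. Cover the part of each polydisc lying in $Z$ by the cells $Q=\{R_j/2<y_j<2R_j,\ j\le k\}$, where the $R_j$ run through the powers of $2$. This cover of $Z$ has bounded multiplicity, and has a subordinate partition of unity $\{\beta_Q\}$ with bounded gradients.

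Fix a lift of a polydisc, and let $t_1,\dots,t_k$ be the images under $\alpha$ of its coordinate loops. For a cell $Q$ take the point $z$ given by Lemma~\ref{L:tame}(2). We define a map $f_Q(\theta_1,\dots,\theta_k)$ one variable at a time. Start from $z$; in the $j$-th step join the map already constructed to its translate by $t_j$ along geodesics, and extend by equivariance. By convexity, the derivative of $f_Q$ in $\theta_j$ has length at most $d_{t_j}(z)$. Extend $f_Q$ equivariantly to the preimage of $Q$ in $\widetilde Z$. Since $f_0$ is bounded on the part of the lifted polydisc where all $\theta_j\in[0,1]$, we have on $Q$
\begin{equation}\label{E:bound}
|df_Q|^2+d(f_Q,f_0)^2\le C\Big(1+\sum_jy_j^{1-2\gamma}\Big),
\end{equation}
with $C$ independent of $Q$. The right side is integrable against $\prod_jdy_j/y_j^2$.

Let $f$ be the barycenter of the maps $f_Q$ with weights $\beta_Q$. The Lipschitz property of barycenters bounds $|df|$ at a point by a constant times $\sum_Q(|df_Q|+d(f_Q,f_0))$, summed over the cells containing the point. The lemma follows from \eqref{E:bound}.
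\end{proof}

\begin{pro}\label{P:exist}
There is an $\alpha$-equivariant harmonic map $u:\widetilde Z\to\tU$ of finite energy.
\end{pro}
\begin{proof}
Exhaust $Z$ by compact domains $Z_i$, and let $u_i$ minimize the energy among equivariant maps that equal $f$ outside $Z_i$. These minimizers exist, and on each compact set they eventually satisfy a Lipschitz bound depending only on the energy of $f$ \cite[\S\S2.4, 2.7]{KS}. Fix $z_0\in\widetilde Z$, and a finite symmetric generating set $S\ni1$ of the image of $\alpha$. Every element of $S$ moves $a_i=u_i(z_0)$ by at most a constant $C$.

We claim that the points $p(a_i)$ lie in the cocompact set given by Lemma~\ref{L:complete} for $L=nC$. If not, some hyperplane or cusp $J$ is active at $p(g^{-1}a_i)$ for all $g\in S^n$. All the translates $\rho(g)J$ are then active at $p(a_i)$, so there are at most $n$ of them by Lemma~\ref{L:active}. Hence $S^jJ=S^{j+1}J$ for some $j<n$. This is a finite orbit, contradicting density.

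We can thus choose $\lambda_i\in\Lambda$ such that the points $\lambda_ia_i$ are bounded. As the action is proper, $\lambda_i\alpha\lambda_i^{-1}$ is constant along a subsequence. A further subsequence of $\lambda_iu_i$ converges to a harmonic map of finite energy, equivariant for a conjugate of $\alpha$. A translate of it is $\alpha$-equivariant. It is smooth, being locally Lipschitz and harmonic with smooth target.
\end{proof}

\subsection{Complex analyticity}
\begin{pro}\label{P:dich}
Suppose that $\dim Z\ge2$. Either $u$ is $\pm$holomorphic, or $Z$ contains uncountably many disjoint, closed, connected, smooth complex hypersurfaces $W$ of finite volume such that $\alpha$ is trivial on $\pi_1(W)$.
\end{pro}
\begin{proof}
We regard $u$ as a map $Z\to V$, and write $\partial u:T^{1,0}Z\to TV\otimes\CC$ for the restriction of $du$. The Siu--Sampson identity \cite{Siu,Sam86} has the form
$$
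d\beta=\big(|\nabla''\partial u|^2+K\big)\,\mathrm{vol},\qquad|\beta|\le C\,|du|\,|\nabla''\partial u|.
$$
Here $-K$ is a positive multiple of the sum of the hermitian sectional curvatures of the pairs $\partial u(e_a),\partial u(e_b)$, for a unitary frame $e_a$. So $K\ge0$. As in \cite{Cor}, multiply by $\eta^2$ for a compactly supported function $\eta$ and integrate by parts. This gives
$$
\int\eta^2\big(|\nabla''\partial u|^2+K\big)\le C'\int|d\eta|^2|du|^2.
$$
Since $Z$ is complete and the energy is finite, we conclude that $K=0$.

By Proposition~\ref{P:curv}, any two vectors $X_1,X_2$ in the image of $\partial u$ satisfy $X_1'\otimes X_2''=X_2'\otimes X_1''$, where primes and double primes denote the components of types $(1,0)$ and $(0,1)$. If both components of $X_1$ are nonzero, then $X_2$ is a multiple of $X_1$. So wherever $\partial u$ has rank at least $2$, its image is of pure type. If this happens at one point, then $u$ is $\pm$holomorphic near it, and hence everywhere by unique continuation \cite[Prop.~4]{Siu}.

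Suppose then that $\partial u$ has rank at most $1$ everywhere. The real rank of $du$ is at most $2$, and where it equals $2$ the kernel of $du$ is a complex hyperplane. If the real rank were at most $1$ everywhere, the image of $\widetilde Z$ would be a point or lie in a geodesic \cite[Thm.~3]{Sam78}. The image of $\alpha$ would then be virtually cyclic, which is impossible. Hence $u(Z)$ has positive two-dimensional Hausdorff measure.

By Sard's theorem in the form \cite[3.4.3]{Fed}, the image of the set where $du$ has rank at most $1$ is null for this measure. By the coarea formula \cite[3.2.22]{Fed}, the integral of the volumes of the remaining fibers is bounded by a multiple of the energy. So almost every nonempty fiber of $u$ is a smooth complex hypersurface of finite volume. We take one component of each.
\end{proof}

\section{Proof of the rigidity theorems}\label{S:rigid}
For uniqueness we return to the ball metric, whose distance we denote $d_\calB$. The following argument is a standard one; compare \cite{SY}.

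\begin{lem}\label{L:psh}
\begin{enumerate}
\item A continuous plurisubharmonic function on $Z$ that grows at most linearly in the Poincar\'e distance is constant.
\item Let $f_1,f_2$ be $\pm$holomorphic maps from a connected complex manifold to $\calB$. Then $d_\calB(f_1,f_2)$ is plurisubharmonic. If it is a positive constant, then $f_1$ and $f_2$ are constant.
\end{enumerate}
\end{lem}
\begin{proof}
On an algebraic curve in $Z$, a function as in (1) is $O(\log\log|t|^{-1})$ at each puncture $t=0$. It therefore extends subharmonically to the complete curve, and is constant there. Any two points lie on such a curve.

For (2), the function $d_\calB$ is convex on $\calB\times\calB$. Off the diagonal its Hessian vanishes only on pairs of vectors tangent to the connecting geodesic. So if the distance is a positive constant, both maps have real rank at most $1$, and hence rank $0$.
\end{proof}

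\begin{pro}\label{P:unique}
If $\alpha:\pi_1(Z)\to\Pi$ has dense image, then there is at most one $\alpha$-equivariant $\pm$holomorphic map $\widetilde Z\to\tU$.
\end{pro}
\begin{proof}
Let $F_1,F_2$ be two such maps. By the Schwarz lemma the maps $pF_i$ are Lipschitz from the Poincar\'e metric to the ball metric, and by density they are not constant. Lemma~\ref{L:psh} gives $pF_1=pF_2$. Thus $F_2=\nu F_1$ for some $\nu\in N$. As $N$ is normal and acts freely, $\nu$ centralizes the image of $\alpha$. Corollary~\ref{C:cent}, applied to a neat subgroup of $\Gamma$, shows that $\nu=1$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{T:maps}]
If $Z$ is a curve then (2) holds, so assume $\dim Z\ge2$. By Lemma~\ref{L:tame}(1), the results of Section~\ref{S:harmonic} apply. If $u$ is $\pm$holomorphic, we obtain (1) from Proposition~\ref{P:unique}. Otherwise the hypersurfaces of Proposition~\ref{P:dich} have finite volume also for a smooth metric on $\overline Z$, and so are algebraic by Bishop's theorem \cite{Bis}.

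By \cite[Thm.~4.1]{Kol}, there is a dominant rational map $Z\dashrightarrow T$ with connected fibers, which contracts an irreducible subvariety through a very general point exactly when the fundamental group of its normalization has finite image under $\alpha$. One of our uncountably many hypersurfaces contains a very general point, so $\dim T\le1$. As $\alpha$ has infinite image, $T$ is a curve. Finally, $\pi_1(V)$ acts freely on a Hadamard manifold, so its finite subgroups are trivial.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{T:rigid}]
Uniqueness follows from Proposition~\ref{P:unique}. For existence we may replace $\Lambda_1$ by a normal subgroup of finite index. Indeed, if $F$ is equivariant for that subgroup, then so is $\alpha(\lambda)F\lambda^{-1}$ for each $\lambda\in\Lambda_1$, and the two maps agree by uniqueness. We can thus assume that both lattices are neat.

The manifold $Z=\tU_1/\Lambda_1$ is a finite \'etale cover of $U_1$. It has a projective simple normal crossing compactification that maps to $\overline Y_1$, and the loops around the boundary components are multitwists. A power of such a loop is a product of commuting powers of meridians, each lying in $\Lambda_1$. By Proposition~\ref{P:merid} and Lemma~\ref{L:tame}, the image of the loop under $\alpha$ is tame. So Proposition~\ref{P:dich} applies.

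Its second alternative cannot occur. Since $\alpha$ is injective, a hypersurface $W$ as there would lift to $\tU_1$, and so would have a holomorphic immersion into the ball. But $W$ is a complete K\"ahler manifold of finite volume and positive dimension, so its bounded harmonic functions are constant.

We obtain an $\alpha$-equivariant $\pm$holomorphic map $F:\tU_1\to\tU_2$, and in the same way an $\alpha^{-1}$-equivariant one $F':\tU_2\to\tU_1$. By Proposition~\ref{P:unique}, both $F'F$ and $FF'$ are the identity.
\end{proof}

\section{Proof of the discreteness of the automorphism group}\label{S:comm}
The strategy in this section, of studying the identity component of the automorphism group through a lattice in it, is that of Farb--Weinberger \cite{FW}.

\begin{proof}[Proof of Theorem~\ref{T:comm}]
We first prove that $\Pi$ has finite index in $G=\Aut^\pm(\tU)$, for which we may assume that $\Gamma$ is neat. As $\tU$ covers a bounded domain, it is Kobayashi hyperbolic, so $G$ is a Lie group acting properly \cite[Ch.~5]{Kob}. On $U$ the Kobayashi metric is bounded below by a multiple of the ball metric, and above by a multiple of a Poincar\'e metric. Its Hausdorff measure is thus a $G$-invariant measure of full support, for which $U$ has finite volume. It follows that $\Pi$ is a lattice in $G$, and that $\Pi^\circ=\Pi\cap G^\circ$ is a lattice in the identity component $G^\circ$. We must show that $G^\circ=1$.

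Let $K$ be a compact connected normal subgroup of $G$. The function
$$
\delta(z)=\max_{k\in K}d_\calB\big(p(kz),p(z)\big)
$$
is continuous, plurisubharmonic and $\Pi$-invariant. It is bounded by a multiple of the Kobayashi diameter of $Kz$, which is a Lipschitz function on $U$. By Lemma~\ref{L:psh}(1), $\delta$ is constant. If $k$ realizes the maximum at one point, then $d_\calB(p(kz),p(z))$ is constant by the maximum principle. So $\delta=0$ by Lemma~\ref{L:psh}(2). Hence $K\subseteq N$, and $K=1$.

Let $A\subseteq G^\circ$ be the product of the solvable radical and the compact factors of a Levi subgroup. By a theorem of Auslander and Wang (see \cite{Gen}), $\Pi\cap A$ is a lattice in $A$. It is virtually polycyclic, torsion-free and normal in $\Pi$, so it is trivial by Corollary~\ref{C:cent}. Then $A$ is compact, and hence trivial. Thus $G^\circ$ is semisimple without compact factors. The group $\Pi^\circ$ meets its center trivially, again by Corollary~\ref{C:cent}, and so embeds as a lattice in the adjoint group, where it has finite index in its normalizer \cite[Ch.~V]{Rag}.

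Suppose that $G^\circ\ne1$. We note that a finite index subgroup of $\Pi$ cannot be generated by two nontrivial commuting subgroups. Indeed, their Zariski closures in the simple group $\PU(n,1)$ would be normal, so one subgroup would be dense, and the other trivial by Corollary~\ref{C:cent}. Since $G^\circ$ has finitely many outer automorphisms, $\Pi^\circ$ and its centralizer in $\Pi$ generate a subgroup of finite index. It follows that $\Pi^\circ$ has finite index in $\Pi$, and that it is an irreducible lattice.

If $G^\circ$ has real rank at least $2$, this contradicts Margulis' normal subgroup theorem \cite{Mar}, because $N$ is infinite and of infinite index. In real rank $1$, the centralizer of an element of infinite order in a lattice is virtually nilpotent. But we saw in the proof of Proposition~\ref{P:merid} that the centralizer of a power of a hyperplane meridian, in any finite index subgroup, is not solvable. Hence $G^\circ=1$.

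Now let $\Gamma$ be arbitrary. Every element of $G$ commensurates $\Pi$, and by Theorem~\ref{T:rigid} every commensuration comes from a unique element of $G$. In particular $\Aut(\Pi)$ is the normalizer $N_G(\Pi)$, and $\Out(\Pi)=N_G(\Pi)/\Pi$ is the finite group of $\pm$holomorphic automorphisms of $U$.
\end{proof}

\appendix
\section{The curvature computation}\label{S:app}
We prove Proposition~\ref{P:curv}. Locally the metric has an $n$-dimensional abelian group of symmetries, and we compute in moment coordinates, as is usual in toric K\"ahler geometry \cite{Abr}.

\subsection{The metric in moment coordinates}
Fix a point of $\calB^\circ$. Whatever is inactive at this point is inactive nearby. By Lemma~\ref{L:active} there are two cases.

\emph{Case I: no cusp is active.} Complete the normals of the active hyperplanes to an orthogonal basis $r_0,\dots,r_n$ with norms $-1,1,\dots,1$, and write $v=r_0+\sum\zeta_jr_j$. In this case the index $j$ runs from $1$ to $n$.

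\emph{Case II: the cusp $e$ is active.} Use coordinates \eqref{E:cusp} for which the active normals are among the $r_j$. In this case $j$ runs from $1$ to $n-1$.

We choose the remaining vectors $r_j$ so that no $\zeta_j$ vanishes at our point. Put $(k_j,\varphi_j)=(k,\varphi)$ if $r_j$ is an active normal, and let both functions be the identity otherwise. Take the holomorphic coordinates $z_j=\log\zeta_j$, together with $z_n=\zeta_n$ in Case II, and put $u_i=z_i+\bar z_i$. In the two cases
$$
\Psi_v=\log s-s+\sum_jk_j(s\exp u_j),\qquad\Psi_v=\log s+\psi(s)+su_n+\sum_jk_j(s\exp u_j).
$$
So $\kappa$ is a function of $u$, and $\omega$ is given by its real Hessian $g=(g_{ik})$.

Put $x_i=\partial\kappa/\partial u_i$. Then $x_j=t\,k_j'(t)$ at $t=s\exp u_j$, which is the function $x_H$ for an active hyperplane, and in Case II we have $x_n=s=\tau:=\tau_e$. Let $w$ be the column vector with entries $w_j=\varphi_j(x_j)$, and with $w_n=\tau$ in Case II. Differentiating the equation $s\Psi_v'=0$ and using \eqref{E:D} gives $d\log s=w^Tdu/D$. Since $dx_j=\varphi_j\,(du_j+d\log s)$ and $d\tau=\tau\,d\log s$, we obtain
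\begin{equation}\label{E:g}
g=\Phi+\frac{ww^T}D,\qquad D=\Delta-\sum_j(\varphi_j-x_j).
\end{equation}
Here $\Phi$ is diagonal with entries $\varphi_j$, and with last entry $0$ in Case II. This matrix is positive definite. We have $|\partial/\partial z_i|^2=|\partial x_i|^2=g_{ii}$, and the fields $\xi_H$ and $\xi_e$ are the corresponding $\partial/\partial z_i$. As $D\ge\Delta/2$, this proves \eqref{E:norms}.

\subsection{The curvature operator}
We have $\partial/\partial u_l=\sum_mg_{lm}\,\partial/\partial x_m$, and the third derivatives of $\kappa$ are symmetric. So the Christoffel symbols are $\Gamma^a_{ik}=\partial g_{ik}/\partial x_a$, and
$$
R_{i\bar hk\bar l}=-\sum_{a,m}g_{ha}\,g_{lm}\frac{\partial^2g_{ik}}{\partial x_a\partial x_m}.
$$
We must show that $Q(\xi)=-\sum R_{i\bar hk\bar l}\,\xi_{ih}\xi_{kl}$ is positive for every nonzero hermitian matrix $\xi$. With $Y=\xi g$, this is
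$$
Q(\xi)=\sum_{i,k,a,m}\frac{\partial^2g_{ik}}{\partial x_a\partial x_m}Y_{ia}Y_{km}.
$$

Each $w_i$ depends only on $x_i$. Let $\Theta$ be the diagonal matrix of the derivatives $\theta_i=dw_i/dx_i$, so that $\theta_j=\varphi_j'$, and $\theta_n=1$ in Case II. Let $b$ be the gradient of $D$, so that $b_j=1-\theta_j$, and $b_n=\Delta'$ in Case II. The Hessian of $D$ is diagonal, with entries $-\varphi_j''$ and, in Case II, $\Delta''$. In Case I all terms below containing $\Delta'$ or $\Delta''$ are zero. Putting $y=w^TY$ and differentiating \eqref{E:g} twice, we get
\begin{align*}
Q={}&\sum_j\varphi_j''\Big(Y_{jj}+\frac{y_j}D\Big)^2-\frac{\Delta''y_n^2}{D^2}+\frac{(\tr\Theta Y)^2+\tr(\Theta Y\Theta Y)}D\\
&-\frac{2\big((\tr\Theta Y)(yb)+y\Theta Yb\big)}{D^2}+\frac{2(yb)^2}{D^3}.
\end{align*}
The numbers $Y_{jj}+y_j/D=(g\xi g)_{jj}/\varphi_j$ are real, so the first sum is nonnegative. With $M=\Theta-bw^T/D$, the last three terms add up to $\big((\tr MY)^2+\tr(MYMY)\big)/D$. Setting $A=gM$, we therefore have
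\begin{equation}\label{E:Q}
D\,Q(\xi)\ge(\tr A\xi)^2+\tr(A\xi A\xi)-\Delta''y_n^2/D.
\end{equation}

\subsection{Positivity}
Since $\Phi b=w-\Theta w$, the matrix
$$
A=\Phi\Theta+\frac{w(\Theta w)^T+(\Theta w)w^T-ww^T}D-\frac{(w^Tb)\,ww^T}{D^2}
$$
is symmetric. For $a\in\RR^n$ put $\ell=w^Ta/D$. Using $(\Theta w)^Ta=D\ell-\sum_j(1-\theta_j)\varphi_ja_j$ and completing squares, we find
\begin{equation}\label{E:A}
a^TAa=\sum_j\theta_j\varphi_j\Big(a_j-\frac{1-\theta_j}{\theta_j}\,\ell\Big)^2+B\ell^2,\qquad B=D-\tau\Delta'-\sum_j(1-\theta_j)\frac{\varphi_j}{\theta_j}.
\end{equation}
Only the active hyperplanes contribute to the sums in $D$ and $B$. By \eqref{E:phi} and \eqref{E:Delta}, with $q=1$ in Case I,
\begin{equation}\label{E:B}
B\ge\frac\Delta q-4n\eps\ge(1-4n\eps)\frac\Delta q>0.
\end{equation}
Hence $A$ is positive definite. In Case I, \eqref{E:Q} now gives $Q(\xi)>0$.

In Case II, \eqref{E:A} has exactly $n$ squares. So $A=T^TT$ for an invertible matrix $T$ whose last row is $\sqrt B\,w^T/D$. The matrix $\xi'=T\xi T^T$ is hermitian and nonzero. The last column of $g$ is $\tau w/D$, which gives $y_n/D=\tau\xi'_{nn}/B$. Thus \eqref{E:Q} becomes
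$$
D\,Q(\xi)\ge(\tr\xi')^2+\tr(\xi'^2)-c\,(\xi'_{nn})^2,\qquad c=\frac{\tau^2\Delta''D}{B^2}.
$$
By \eqref{E:Delta}, \eqref{E:B}, \eqref{E:eps} and $D\le\Delta$, we have
$$
c\le\frac{1+\frac1{2n}}{(1-4n\eps)^2}<1+\frac1n.
$$
On the other hand, the Cauchy--Schwarz inequality applied to $\xi'_{nn}=\tr\xi'-\sum_{j<n}\xi'_{jj}$ gives
$$
(\tr\xi')^2+\tr(\xi'^2)\ge\Big(1+\frac1n\Big)(\xi'_{nn})^2,
$$
and the left side is positive. Hence $Q(\xi)>0$, which completes the proof of Proposition~\ref{P:curv}. \qed

\end{document}
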